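\documentclass[reqno]{amsart}

\usepackage{geometry}
\usepackage[english]{babel}
\usepackage{amssymb,amsfonts}

\def\SL{\mathrm{SL}}
\def\SU{\mathrm{SU}}
\def\Sp{\mathrm{Sp}}
\def\PSL{\mathrm{PSL}}
\def\PSp{\mathrm{PSp}}
\def\El{\mathrm{E}}
\def\SAut{\mathrm{SAut}}
\def\Sym{\mathrm{Sym}}
\def\Alt{\mathrm{Alt}}
\def\Hom{\mathrm{Hom}}
\def\core{\mathrm{core}}
\def\hh{\mathfrak{h}}
\def\W{\mathcal{W}}
\def\V{\mathcal{V}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\begin{document}

\title[The finite simple quotients of large rank\ldots]{The finite simple quotients of large rank\\
of the cubulated hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The finite simple groups of large rank are known to be quotients of the modular group.
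We prove that this remains true when the modular group is replaced by any non-elementary cubulated hyperbolic group,
by the fundamental group of any orientable hyperbolic $3$-manifold of finite volume, or by any irreducible Coxeter group
which is neither finite nor affine. The bound on the rank does not depend on the field.
The same construction maps each of these groups onto $\SL_n(\Z)$, $\Sp_{2n}(\Z)$ and $\SAut(F_n)$ for all large $n$.
\end{abstract}

\keywords{Simple group; classical group; generation; hyperbolic group; Coxeter group}
\subjclass[2020]{20D06, 20F05, 20F67, 20F55, 57K32}

\maketitle

\section{Introduction}

Given a finitely generated group $\Gamma$, one may ask which finite simple groups are quotients of $\Gamma$.
For the modular group $\PSL_2(\Z)\cong C_2\ast C_3$ this is the $(2,3)$-generation problem.
Liebeck and Shalev \cite{LS96} showed that every finite simple classical group of sufficiently large rank is $(2,3)$-generated.
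Explicit generators have been found for many families by perturbing a pair of permutation matrices in a few coordinates:
see \cite{TWG} and, for the groups $\Omega_{2k+1}(q)$, the work of Pellegrini and Tamburini Bellani \cite{PT}.

Similar results are known for other Fuchsian groups. Higman conjectured that each of them maps onto all but finitely many
alternating groups. This was proved by Everitt \cite{Ev}, following Conder's work \cite{Co} on the triangle group $(2,3,7)$;
see also \cite{LS04}. Many classical groups of large rank, as well as $\SL_n(\Z)$ for $n\geq 287$, are quotients of that
triangle group \cite{LT,LTW}. Quotients of Lie type of more general Fuchsian groups were obtained by character theory in \cite{LS05,LST}.

These proofs depend on the special form of the presentations of Fuchsian groups, and much less is known in higher dimension.
The fundamental group of a hyperbolic $3$-manifold of finite volume has infinitely many simple quotients of type $\PSL_2$ \cite{LR}.
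The analogue of Higman's conjecture holds for the Kleinian group of minimal covolume \cite{CMT}.
Alternating quotients with separation properties were constructed for free groups in \cite{Wi} and for right-angled Coxeter groups in \cite{Bu}.
The existence of finite simple quotients of unbounded rank of hyperbolic groups is discussed in \cite{CCKW}.

In this paper we show that the behaviour of the modular group in large rank is shared by a very wide class of groups.
Call a group \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex.

\begin{theorem}\label{main}
Let $\Gamma$ be one of the following groups:
\begin{itemize}
\item[(i)] a non-elementary cubulated hyperbolic group;
\item[(ii)] the fundamental group of an orientable hyperbolic $3$-manifold of finite volume;
\item[(iii)] an irreducible Coxeter group of finite rank which is neither finite nor affine;
\item[(iv)] a lattice in $\mathrm{Isom}(\HH^d)$, $d\geq 3$, in which the stabilizer of some hyperplane acts on that hyperplane with finite covolume.
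\end{itemize}
Then there is an integer $n_0=n_0(\Gamma)$ such that, for all $n\geq n_0$ and all prime powers $q$, the group $\Gamma$ maps onto each of
$$\Alt(n),\quad \SL_n(q),\quad \SU_n(q^2),\quad \Sp_{2n}(q),\quad \Omega_{2n+1}(q),\quad \Omega^+_{2n}(q),\quad \Omega^-_{2n}(q).$$
In particular, every finite simple group of sufficiently large Lie rank or alternating degree is a quotient of $\Gamma$.
\end{theorem}

The proof does not require the target group to be finite. Write $\El_n(R)$ for the group generated by the elementary matrices over a ring $R$,
and $\SAut(F_n)$ for the group of those automorphisms of the free group $F_n$ which have determinant $1$ on $\Z^n$.

\begin{theorem}\label{rings}
Let $\Gamma$ be as in Theorem \ref{main} and let $R\neq 0$ be a finitely generated associative ring with $1$.
For all sufficiently large $n$, the group $\Gamma$ maps onto $\El_n(R)$, onto $\Sp_{2n}(\Z)$ and onto $\SAut(F_n)$.
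In particular, it maps onto $\SL_n(\Z)$.
\end{theorem}

Class (i) contains the modular group and all cocompact Fuchsian groups. It also contains the non-elementary finitely presented $C'(1/6)$ groups \cite{Ws} and
the random groups of density less than $1/6$ \cite{OW}. Class (iv) contains the Bianchi groups.
By case (ii), every orientable hyperbolic $3$-manifold of finite volume has a connected cover of every sufficiently large degree,
which may be chosen without intermediate covers. This includes the non-Haken homology spheres, whose groups are perfect and do not split.

Some restriction on the rank is necessary: for instance, no group $\PSp_4(2^f)$ is $(2,3)$-generated \cite{LS96}.
We do not compute $n_0$, so Theorem \ref{main} does not decide the $(2,3)$-generation of any individual group.
The case of hyperbolic groups which are not cubulated remains open. By \cite{KW}, a proof for all non-elementary hyperbolic groups would imply that
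every hyperbolic group is residually finite.

Our generators are again perturbations of permutations. The perturbation is a bending in the sense of Johnson and Millson \cite{JM}.
It is carried out along a hyperplane which may cross its own translates, by reading edge paths as words in partially commuting letters,
as Haglund and Wise do in \cite{HW}. For permutations, it plays the role of the joining of coset diagrams along handles, due to Higman and Conder \cite{Co}.
The main tasks are to identify the group generated without using a presentation of $\Gamma$, and to reach every large degree.

In Section \ref{prel} we define bending and isolate four conditions on a hyperplane. In Section \ref{quot} we use them to choose a finite quotient of $\Gamma$.
In Section \ref{inf} we construct actions on infinite sets which contain $3$-cycles, and in Section \ref{gen} we turn them into the required epimorphisms.
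The four conditions are verified in Section \ref{cases}, and the two theorems are deduced in Section \ref{concl}.

\section{Preliminary results}\label{prel}

Groups act on the left. We write $N'$ and $N''$ for the first two derived subgroups of $N$, and $\core(K)$ for the largest normal subgroup of $\Gamma$
contained in $K$. A permutation is \emph{finitary} if it moves finitely many points, and $\Alt(Y)$ is the group of even finitary permutations of $Y$.
We use the following standard facts; for (P2) and (P3) see \cite[Theorems 3.3D and 8.2A]{DM}.
\begin{itemize}
\item[(P1)] If $|Y|,|Y'|\geq 3$ and $Y\cap Y'\neq\emptyset$, then $\Alt(Y)$ and $\Alt(Y')$ generate $\Alt(Y\cup Y')$.
\item[(P2)] A primitive group on an infinite set $Y$ which contains a nontrivial finitary permutation contains $\Alt(Y)$.
\item[(P3)] For infinite sets $Y,Y'$, each isomorphism $\Alt(Y)\to\Alt(Y')$ is induced by a unique bijection $Y\to Y'$.
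\item[(P4)] A proper subdirect product of finitely many nonabelian simple groups projects, on some pair of factors, onto the graph of an isomorphism.
\end{itemize}

We treat all target groups at once. Let $X$ be a finite set divided into one or two parts $X_k$, called \emph{colours}, and set $A=\prod_k\Alt(X_k)$.
The second colour is needed only for $\Omega_{2n}^-(q)$. A group $G\geq A$ \emph{has supports in $X$} if subgroups $G_Y\leq G$, $Y\subseteq X$, are given such that:
\begin{itemize}
\item $G_Y\leq G_{Y'}$ if $Y\subseteq Y'$, and $[G_Y,G_{Y'}]=1$ if $Y\cap Y'=\emptyset$;
\item $\pi G_Y\pi^{-1}=G_{\pi Y}$ for $\pi\in A$, and $G_Y$ contains the elements of $A$ which fix $X\setminus Y$ pointwise.
\end{itemize}
It follows that
\begin{equation}\label{restr}
\textrm{for } g\in G_Y \textrm{ and } \pi\in A, \textrm{ the element } \pi g\pi^{-1} \textrm{ depends only on } g \textrm{ and } \pi_{|Y}.
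\end{equation}
We say that $G$ has \emph{type} $(m,r)$ if $G=\langle A,B\rangle$, where $B=\langle a_1,\ldots,a_r\rangle$ is a perfect subgroup of $G_Y$ for a set $Y$
having $m$ points of each colour. For example, $\Alt(X)$ has type $(0,0)$.

From now on, $\Gamma$ is a finitely generated group acting on a CAT(0) cube complex $C$. We assume that the action is \emph{without inversions}, that is,
no element exchanges the two half-spaces of a hyperplane. This can always be achieved by cubical subdivision.
Fix a hyperplane $\hh$ and set
$$H=\{g\in\Gamma\mid g\hh=\hh\},\qquad D=\{g\in\Gamma\mid g\hh \textrm{ crosses } \hh\}.$$
Then $D=D^{-1}=HDH$ and $1\notin D$. Choose a positive side of $\hh$, and hence of each $g\hh$.
Fix an edge dual to $\hh$, with ends $v^-$ on the negative side and $v^+$ on the positive side.
The positive ends of the edges dual to $\hh$ span a connected subcomplex, whose edges are dual to hyperplanes crossing $\hh$; the same holds for the negative ends.
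A path in one of these two subcomplexes is said to \emph{run along} $\hh$.

We call $\hh$ \emph{admissible} if:
\begin{itemize}
\item[(A1)] $H$ and $D$ are closed in the profinite topology of $\Gamma$;
\item[(A2)] $D$ contains no coset of a subgroup of finite index;
\item[(A3)] some element of $\Gamma$ maps a half-space of $\hh$ properly into itself, and $\Gamma/\core(H)$ is not virtually abelian;
\item[(A4)] for each normal subgroup $N$ of finite index, there is a subgroup $K\geq H$ of finite index such that no element of $D$ centralizes $N$ modulo $\core(K)$.
\end{itemize}

Suppose that a homomorphism from $\Gamma$ to a group $G$ is given. We denote elements of $\Gamma$ and their images by the same letters.
Let $\beta\in G$ commute with $H$ and with $d\beta d^{-1}$ for all $d\in D$.
Label an oriented edge by $g\beta g^{-1}$ if it crosses $g\hh$ from the negative to the positive side, and by the inverse if it goes the other way.
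All other edges have label $1$. For vertices $v,w$, let $P(v,w)$ be the product of the labels along an edge path from $v$ to $w$.

\begin{lemma}\label{bend}
The element $P(v,w)$ does not depend on the path, and $\rho_v(\gamma)=P(v,\gamma v)\gamma$ defines a homomorphism $\rho_v:\Gamma\to G$.
Moreover, $\rho_v(\gamma)=P(v,w)\rho_w(\gamma)P(v,w)^{-1}$, and the images $J_v=\rho_v(\Gamma)$ satisfy
\begin{equation}\label{J}
J_v=P(v,w)J_wP(v,w)^{-1},\qquad J_{\gamma v}=\gamma J_v\gamma^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Parallel edges of a square have equal labels, and adjacent edges have commuting labels. Since $C$ is simply connected, $P(v,w)$ is well defined.
The remaining claims follow from $P(u,v)P(v,w)=P(u,w)$ and $\gamma P(v,w)\gamma^{-1}=P(\gamma v,\gamma w)$.
\end{proof}

We call $\rho_v$ the \emph{bending by $\beta$}, and write $\rho^\beta_v$ when necessary.
A subset $\Delta$ of a $\Gamma$-set $X$ is \emph{clear} if it is $H$-invariant and $d\Delta\cap\Delta=\emptyset$ for all $d\in D$.
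We may bend by any element which commutes with $H$ and is supported on a clear set.

\begin{lemma}\label{clear}
Let $\Delta\subseteq X$ be clear, let $\sigma\in\Sym(\Delta)$ commute with $H$, and set $\rho=\rho^\sigma_{v^+}$.
Then $\rho(h)x=hx$ for all $h\in H$ and $x\in\Delta$, and $\Delta$ is also clear for the action $\rho$.
\end{lemma}

\begin{proof}
The labels of a path running along $g\hh$ fix $g\Delta$ pointwise. This gives the first claim.
For $d\in D$, take a square in which $\hh$ and $d\hh$ cross, and let $w$ be its vertex on the positive side of both.
Then $P(v^+,w)$ fixes $\Delta$ and $P(w,dv^+)$ fixes $d\Delta$.
So $\rho(d)\Delta=P(v^+,w)d\Delta$ is disjoint from $P(v^+,w)\Delta=\Delta$.
\end{proof}

A \emph{level} is a normal subgroup $N$ of finite index with $N\cap D=\emptyset$.
A \emph{wall} of level $N$ is an $N$-orbit $W$ on $\Gamma\hh$. No two hyperplanes in $W$ cross.
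Two walls \emph{cross} if they contain crossing hyperplanes.
For $\gamma\in N$, let $c_W(\gamma)$ be the signed number of times that a path from $v$ to $\gamma v$ crosses hyperplanes of $W$.
This defines a homomorphism $c_W:N\to\Z$, independent of $v$. For the conjugation action of $\Gamma$ on $\Hom(N,\Q)$ we have $gc_W=c_{gW}$.
The subspace $\Q c_W$ is the \emph{direction} of $W$.

\begin{lemma}\label{tree}
Take some pairwise non-crossing walls of level $N$. Let $T$ be the tree whose edges are their hyperplanes and whose vertices are the components of
the $1$-skeleton of $C$ with the dual edges removed. Then some of these walls, $W_1,\ldots,W_k$, have linearly independent classes $c_{W_i}$ if and only if
the graph $N\backslash T$ remains connected when the edges $W_1,\ldots,W_k$ are removed.
\end{lemma}

\begin{proof}
Projecting paths gives an epimorphism $N\to\pi_1(N\backslash T)$. The class $c_{W}$ factors through it, and counts with signs the passages through the edge $W$.
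These counts are independent exactly when the given edges lie outside some spanning tree.
\end{proof}

Two walls $W_1,W_2$ are \emph{adjacent} if they do not cross and $c_{W_1},c_{W_2}$ are linearly independent.
For the tree $T$ of such a pair, $N\backslash T$ has one vertex and two loops. So, recording in order the crossings with $W_1$ and $W_2$, we get an epimorphism
\begin{equation}\label{psi}
\psi:N\to F_2=\langle f_1,f_2\rangle.
\end{equation}
In particular, $(c_{W_1},c_{W_2})$ maps $N$ onto $\Z^2$.

\section{The choice of a finite quotient}\label{quot}

In Sections \ref{quot}, \ref{inf} and \ref{gen} we assume that $\hh$ is admissible.

\begin{proposition}\label{level}
There is a level $N$ such that:
\begin{itemize}
\item[(i)] the adjacency graph on the walls of level $N$ is connected and has at least one edge;
\item[(ii)] $\Gamma/N$ acts faithfully on the set of directions of these walls.
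\end{itemize}
\end{proposition}

\begin{proof}
By (A1), every sufficiently small normal subgroup of finite index is a level. Abbreviate $c_{N\hh}$ to $c_N$, and let $T_N$ be the tree of the wall $N\hh$.
The group $N$ is transitive on the edges of $T_N$. By (A3), the edge $\hh$ lies on the axis of an element of $N$, so all vertices have degree at least $2$.
Moreover, $T_N$ is not a line. Otherwise, the kernel of $N$ on $T_N$ would be a subgroup of $H$ with virtually cyclic quotient in $N$.
Intersecting its finitely many conjugates, we would find that $\Gamma/\core(H)$ is virtually abelian.

Fix a level $N_1$. Since $H$ is closed, any finite set of edges of $T_{N_1}$ injects into $N\backslash T_{N_1}$ when $N$ is small enough.
As $N_1$ has at most two orbits on vertices, we may choose $N$ so that every vertex of this finite graph meets at least two edges.
The graph then contains a cycle, and $c_N\neq0$ by edge-transitivity. Call this level $N_0$.

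By Lemma \ref{tree}, $N_0$ is transitive on the vertices of $T=T_{N_0}$, which therefore have degree at least $3$.
For all small $N\leq N_0$, the finite graph $N\backslash T$ is vertex-transitive and edge-transitive, and each vertex meets at least three edges.
Such a graph cannot be disconnected by removing two edges. This is obvious if it has one vertex. Otherwise, it is obtained from a connected
vertex-transitive simple graph by giving all edges the same multiplicity, and the edge connectivity of that simple graph equals its valency \cite[Lemma 3.3.3]{GR}.
Let $S_N$ be the stabilizer of $\Q c_N$ in $\Gamma$, and set $E_N=\core(S_N)$. By Lemma \ref{tree}, for all small $N$ we have $c_N(N)=\Z$ and
\begin{equation}\label{stab}
S_N\cap N_0=(H\cap N_0)N.
\end{equation}
If $N\leq \tilde N$ are levels, the restriction of $c_{\tilde N}$ to $N$ is a positive multiple of $\sum_{g\in \tilde N/N}gc_N$.
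Hence $\gamma c_N=\pm c_N$ implies $\gamma c_{\tilde N}=\pm c_{\tilde N}$, with the same sign. In particular, $S_N$ and $E_N$ decrease with $N$.
We show that $E_N$ is the required level when $N$ is small enough.

Let $K_0$ be the kernel of $c_{N_0}$ modulo $3$. It is normalized by $H$ and contains $H\cap N_0$, so $HK_0\cap N_0=K_0$.
Choose $K$ for $N_0$ as in (A4). Intersecting it with $HK_0$, we may assume $K\cap N_0\leq K_0$. For $N\leq K$, equation \eqref{stab} gives
$$[E_N,N_0]\leq E_N\cap N_0\leq \core(K).$$
So $E_N\cap D=\emptyset$, and $E_N$ is a level. Also, $[E_N,N_0]\leq K_0$, so $E_N$ fixes $c_{N_0}$ modulo $3$.
Thus the sign above is $+$ for all $\gamma\in E_N$: the group $E_N$ fixes $c_N$.
It follows that $c_{E_N}$ restricts to a positive multiple of $c_N$.
Since restriction from $\Hom(E_N,\Q)$ to $\Hom(N,\Q)$ is injective and equivariant, the stabilizer of $\Q c_{E_N}$ is $S_N$. This proves (ii) for the level $E_N$.

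To prove (i), denote by bars the closures in the profinite completion of $\Gamma$. Set $S=\bigcap_N\overline{S_N}$ and $E=\bigcap_N\overline{E_N}$.
By \eqref{stab}, both $S\cap\overline{N_0}$ and $E\cap\overline{N_0}$ lie in $\overline H$. Hence $S$ is covered by finitely many translates of $\overline H$, and
$\overline DE$ is a finite union of translates of $\overline D$.
The group $H$ has infinite index by (A3). So, by (A1) and (A2), both $\overline H$ and $\overline D$ have empty interior.
Therefore, the complement $U$ of $\overline DE\cup S$ is open and dense.
For each $s$ in a finite generating set of $\Gamma$, choose $t_s\in\Gamma\cap U\cap s^{-1}U$.
The elements $t_s$ and $st_s$ generate $\Gamma$. By compactness, for small $N$ none of them lies in $DE_N\cup S_N$.
So each of them maps the wall $E_N\hh$ to an adjacent wall. As $\Gamma$ is transitive on walls, (i) follows.
\end{proof}

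Fix a level $N$ as in Proposition \ref{level}, and let $\W$ be its set of walls. Set $Q=\Gamma/N$, and call $H_Q$ the image of $H$ in $Q$.
Fix also two adjacent walls $W_1,W_2$ and the corresponding epimorphism \eqref{psi}.
Every $c_W$ maps $N$ onto $\Z$, so two classes with the same direction agree up to sign.

A \emph{handle} in a $\Gamma$-set is a clear $H$-orbit isomorphic to $H/(H\cap N)$. In the regular set $Q$, every coset $H_Qt$ is a handle.
We attach to it the wall $W(t)=t^{-1}N\hh$. The union of the handles of two adjacent walls is clear.
A \emph{leaf} is a finite transitive $\Gamma$-set, with a chosen handle, on which $\Gamma$ acts by even permutations.

Let $\Delta$ be a clear subset of a $\Gamma$-set $X$. Consider the pairs $(v,x)$, with $v$ a vertex of $C$ and $x\in X$. An \emph{inner move} is one of the following:
\begin{itemize}
\item replace $(v,x)$ by $(\gamma v,\gamma x)$, where $\gamma\in\Gamma$;
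\item replace $(v,x)$ by $(w,x)$, where $v,w$ are joined by an edge which is not dual to any $g\hh$ with $x\in g\Delta$.
\end{itemize}

\begin{lemma}\label{inner}
\begin{itemize}
\item[(i)] Let $X=Q$, and let $\Delta$ be one handle or the union of the handles of two adjacent walls. Then any two pairs are connected by inner moves.
\item[(ii)] Let $X$ be a leaf with handle $\Delta$. Then any pair is connected by inner moves to $(v^-,x)$ or to $(v^+,x)$ for some $x\in\Delta$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Every pair can be moved to the form $(v,1)$. For such pairs, the forbidden edges are those dual to the one or two given walls.
By Lemma \ref{tree}, $N$ is transitive on the components which remain after removing these edges.

(ii) Move the pair to $(v,x)$ with $x\in\Delta$, and follow a path from $v$ to $v^+$. If a forbidden edge is met, it is dual to some $g\hh$ with $x\in g\Delta$.
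Stop before crossing it, apply $g^{-1}$, and run along $\hh$ to $v^-$ or $v^+$. These last moves are inner because $\Delta$ is clear.
\end{proof}

\section{Generators acting on an infinite set}\label{inf}

A \emph{configuration} is a set $I$ which is the union of finitely many subsets, called \emph{lines}.
Each line is identified with $\Z$ and has a \emph{type} $W\in\W$. We require that:
\begin{itemize}
\item each point lies on at most two lines;
\item two lines have at most one point in common, and they meet only if their types are adjacent;
\item the graph whose vertices are the lines and whose edges are the meeting points is a tree.
\end{itemize}
Let $\sigma_W\in\Sym(I)$ translate each line of type $W$ by $1$ and fix all other points. Let $\Gamma$ act on $Q\times I$ through the first factor, and define
\begin{equation}\label{s0}
\sigma_0(t,i)=(t,\sigma_{W(t)}(i)).
\end{equation}
We call the sets $Q\times\{i\}$ \emph{pieces} and the sets $\{t\}\times I$ \emph{fibres}. The permutation $\sigma_0$ commutes with $H$.
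Its support meets each piece in the handles corresponding to the lines through $i$, so it is clear.

In the rest of this section, $\Gamma$ acts on $Q\times I$ through the bending $\rho_v$ by $\sigma_0$, for a fixed vertex $v$.
All labels preserve the fibres. So $\Gamma$ permutes the fibres as it permutes $Q$, and $N$ preserves each of them.
An edge dual to $g\hh$ acts on the fibre of $t$ as $\sigma_W^{\pm1}$, where $g\hh\in tW$. It follows that
\begin{equation}\label{far}
\begin{array}{c}
\textrm{in the fibre of } t, \textrm{ an element } \gamma\in N \textrm{ translates by } c_{tW}(\gamma)\\
\textrm{all but finitely many points of each line of type } W.
\end{array}
\end{equation}
Thus $N$ acts by eventual translations, as in the Houghton groups, and $N'$ acts by finitary permutations.

The action is transitive. Indeed, attach to a pair $(w,x)$ the orbit of the point $P(v,w)x$. This orbit is unchanged by inner moves, and also by the move from
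$(v^+,x)$ to $(v^-,\sigma_0x)$. The former connect all pairs in one piece, by Lemma \ref{inner}(i), and the latter connect consecutive pieces of a line.
Consequently, $N$ is transitive on each fibre.

\begin{lemma}\label{marker}
Let $\nu$ be a positive integer, and let $u\in N$ satisfy $\psi(u)\neq1$. There is a configuration $I$, with at least $\nu$ lines of each type, such that
$u$ acts nontrivially on $Q\times I$ and $N''$ induces the group $\prod_{t\in Q}\Alt(\{t\}\times I)$.
\end{lemma}

\begin{proof}
Take a ball about $1$ in $F_2$ whose radius exceeds the distance from $v$ to $uv$. Start with the cosets $\langle f_1\rangle w$ and $\langle f_2\rangle w$ which meet this ball,
regarded as lines of types $W_1$ and $W_2$. Attach further lines one at a time, at points outside the ball.
Whatever lines are attached, $u$ maps the point $(1,1)$ to $(1,\psi(u))$.
By Proposition \ref{level}(i), we can introduce all types and then increase at will the number of lines of each type.
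Let $\mu(\ell)$ be the number of lines whose type has direction $\ell$. We arrange that each type occurs at least $\nu$ times and that the numbers $\mu(\ell)$ are distinct primes.
There are at least two directions.

We first describe $\mu(\ell)$ in terms of the action of $N$ on $I=\{1\}\times I$.
Choose $\delta\in N$ such that $c_W(\delta)=0$ exactly for the walls $W$ of direction $\ell$, and $\gamma\in N$ such that $c_W(\gamma)=\pm1$ for these walls.
By \eqref{far}, the set of points with finite $\langle\delta\rangle$-orbit differs by a finite set from the union of the lines of direction $\ell$.
Let $I(\ell)$ be the set of points $i$ with infinite $\langle\gamma\rangle$-orbit such that $\gamma^ji$ has finite $\langle\delta\rangle$-orbit for all large $j$.
Each line of direction $\ell$ has exactly one end towards which $\gamma$ moves points, and it moves them by one step. Hence
\begin{equation}\label{mu}
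\mu(\ell) \textrm{ is the number of } \langle\gamma\rangle\textrm{-orbits on } I(\ell).
\end{equation}

Next, we show that $N$ is primitive on $I$. Consider a system of blocks.

\noindent\textbf{Case 1.} The blocks have finite size $k$. If one point of a block has finite orbit under a subgroup of $N$, so do all its points.
Hence $I(\ell)$ is a union of blocks, and these are permuted freely by $\langle\gamma\rangle$. By \eqref{mu}, $k$ divides every $\mu(\ell)$. So $k=1$.

\noindent\textbf{Case 2.} The blocks are infinite. A given block contains infinitely many points of a half-line, of type $W$ say.
By \eqref{far}, $\ker c_W$ stabilizes this block and, being normal, it stabilizes every block.
Take an element of $N$ which moves the distant points of the half-line one step outwards. It generates $N$ modulo $\ker c_W$, and some positive power of it
maps one point of the block to another. So there are finitely many blocks.
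Now, for every wall $\tilde W$, some block has infinitely many points on a line of type $\tilde W$, and hence $\ker c_{\tilde W}$ stabilizes every block.
Since $\ker c_{W_1}$ and $\ker c_{W_2}$ generate $N$, there is only one block.

An infinite primitive group is not abelian. So $N'$ acts nontrivially and, by (P2), $N''$ induces $\Alt(I)$ on $I$.
By conjugation, it induces the alternating group on every fibre.
Suppose that it does not induce their direct product. By (P3) and (P4), there is a unique $N''$-equivariant bijection between the fibres of two distinct elements $t,t'\in Q$.
By uniqueness, it is $N$-equivariant. By \eqref{far}, the number in \eqref{mu}, computed in the fibre of $t$, is $\mu(t^{-1}\ell)$.
Thus $\mu(t^{-1}\ell)=\mu(t'^{-1}\ell)$ for all $\ell$. As $\mu$ is injective, Proposition \ref{level}(ii) gives $t=t'$, a contradiction.
\end{proof}

\section{Generators for large finite degree}\label{gen}

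Fix integers $m,r\geq0$, the number of colours and, for each colour $k$, a finite disjoint union $L_k$ of leaves, possibly empty.
We construct a homomorphism from $\Gamma$ to any group $G$ of type $(m,r)$ with supports in $X$, provided that each $|X_k|$ is large enough in terms of these data and
\begin{equation}\label{cong}
|X_k|\equiv|L_k|\pmod{2|Q|}.
\end{equation}
There are four steps. The first two do not depend on $X$ or $G$.

\smallskip
\noindent\textbf{Step 1.} For each colour $k$ we make a list of \emph{junctions}. A junction consists of one or two disjoint lines, each with a marked point,
possibly a leaf, and an involution $\tau$ commuting with $H$. The list contains:
\begin{itemize}
\item[(a)] for each $t\in Q$, two lines of types $W(1)$ and $W(t)$ with marked points $i$ and $j$, where $\tau$ exchanges $(h,i)$ and $(ht,j)$ for all $h\in H_Q$;
\item[(b)] for each leaf in $L_k$, with handle $Hx$, a line of type $W(1)$ with marked point $i$, where $\tau$ exchanges $(h,i)$ and $hx$ for all $h\in H_Q$.
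\end{itemize}
Repeating a junction of kind (a) if necessary, we make the length of each list odd.

For each junction, consider the union of its leaf and of the sets $Q\times\lambda$, where $\lambda$ runs over its lines.
Let $\Gamma$ act on this \emph{junction set} through the bending by $\tau\sigma_0$, where $\sigma_0$ is given by \eqref{s0} and is trivial on the leaf.
As in \eqref{far}, $N'$ acts by finitary permutations. Let $M\trianglelefteq\Gamma$ consist of the elements of $N''$ which act trivially on all junction sets.

\smallskip
\noindent\textbf{Step 2.} Choose $u\in N''$ with $\psi(u)\neq1$. Some positive power of $u$ lies in $M$. Apply Lemma \ref{marker} to this power, obtaining a configuration $I_1$.
The image of $M$ is a nontrivial normal subgroup of $\prod_t\Alt(\{t\}\times I_1)$. It is normalized by $\Gamma$, which permutes the factors transitively, so it is the whole product.
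If there is a second colour, take a further power of $u$ acting trivially on $Q\times I_1$, and apply Lemma \ref{marker} to it, obtaining $I_2$.
By the same argument, the kernel of $M$ on $Q\times I_1$ induces $\prod_t\Alt(\{t\}\times I_2)$. So, for every vertex $v$,
\begin{equation}\label{full}
\rho^{\sigma_0}_v(M)=\prod_k\prod_{t\in Q}\Alt(\{t\}\times I_k).
\end{equation}
We take $\nu$ so large that we can assign distinct lines of $I_k$, of the right types, to the junctions of colour $k$, and still have $mr$ further lines of type $W(1)$.
We call the latter \emph{twisted}.

Let $F^{(k)}\subset I_k$ consist of four consecutive points of a line, none of which is a meeting point.
Only finitely many sets $(X,\Delta)$ of Lemma \ref{inner} are relevant here: those in part (i), and the leaves in the sets $L_k$.
For each of them, fix sequences of inner moves which realize the lemma for all pairs whose vertex is $v^-$ or $v^+$.
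Let $\V$ be the finite set of vertices which occur.
For each $v\in\V$ and each $3$-cycle on one of the sets $\{t\}\times F^{(k)}$, use \eqref{full} to choose $\gamma\in M$ such that $\rho_v^{\sigma_0}(\gamma)$ is that $3$-cycle.
Let $\kappa$ bound the distances from $v$ to $\gamma v$ for these finitely many choices.

\smallskip
\noindent\textbf{Step 3.} In each line, fix a finite \emph{central interval} containing its meeting points and its points in $F^{(k)}$.
Replace each line $\lambda$ by a cycle $\Z/n_\lambda\Z$, with $n_\lambda$ so large that the cycle has a point at distance more than $2\kappa+2$ from the central interval.
Mark one such point on each line which is twisted or assigned to a junction. For twisted lines, take $n_\lambda$ odd.
This gives finite sets $\tilde I_k$, with
\begin{equation}\label{count}
|\tilde I_k|-1=\sum_\lambda(n_\lambda-1),
\end{equation}
where $\lambda$ runs over the lines of $I_k$. We can make $|\tilde I_k|$ any sufficiently large even number. By \eqref{cong}, we may therefore identify
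$$X_k=(Q\times\tilde I_k)\sqcup L_k.$$
This makes $X$ a $\Gamma$-set. Since $|\tilde I_k|$ is even, $\Gamma$ acts through $A$.

Define $\sigma_0$ by \eqref{s0}, let $\tau$ now be the product of the involutions of all the junctions, and set $\sigma=\tau\sigma_0$.
By \eqref{count}, $\sigma_0$ has sign $(-1)^{|H_Q|}$ on $X_k$. So does $\tau$, because the number of junctions is odd. Hence $\sigma\in A$.
It commutes with $H$ and is supported on the clear set $\Delta$ formed by the support of $\sigma_0$ and the handles of the leaves.

\smallskip
\noindent\textbf{Step 4.} Let $B=\langle a_1,\ldots,a_r\rangle\leq G_Y$ be as in the definition of type $(m,r)$.
Divide the points $(1,i)$, where $i$ is the marked point of a twisted line, into sets $Y_1,\ldots,Y_r$ having $m$ points of each colour.
Let $b_j\in G_{Y_j}$ be the conjugate of $a_j$ by an element of $A$ mapping $Y$ to $Y_j$. Set
$$b=\prod_{h\in H_Q}\prod_{j=1}^r hb_jh^{-1},\qquad Z=\bigcup_{h\in H_Q}\bigcup_{j=1}^r hY_j.$$
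The factors of $b$ are well defined by \eqref{restr}. They have disjoint supports and are permuted by $H$. So $b\in G_Z\leq G_\Delta$ commutes with $H$.

\smallskip
We bend the homomorphism $\Gamma\to A\leq G$ by $\beta=b\sigma$, and write $J_v$ for the image of $\rho_v^\beta$.

\begin{lemma}\label{three}
For all $v\in\V$, $t\in Q$ and all colours $k$, the group $J_v$ contains $\Alt(\{t\}\times F^{(k)})$.
\end{lemma}

\begin{proof}
Let $\gamma\in M$ be one of the elements chosen for $v$ in Step 2. We show that $\rho_v^\beta(\gamma)$ is the corresponding $3$-cycle.

Consider first $\rho_v^\sigma(\gamma)$. The image of a point is obtained by applying $\gamma$, which preserves each piece and each leaf, and then at most $\kappa$
conjugates $g\sigma^{\pm1}g^{-1}$. Each of these moves a point at most one step along a line, possibly passing through a junction.
If the point starts within distance $\kappa$ of the central intervals, the computation is the same as in $Q\times I_k$.
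Otherwise, it never meets the central intervals. It is then the same as in a junction set, or in $Q\times\lambda$ for a single infinite line $\lambda$,
and on these sets $\gamma$ acts trivially. Hence $\rho_v^\sigma(\gamma)$ is the required $3$-cycle.

In the product defining $\rho_v^\beta(\gamma)$, move all permutations to the right. This gives
$$\rho_v^{b\sigma}(\gamma)=\theta\,\rho_v^\sigma(\gamma),\qquad \theta=\prod_j\pi_jb^{\pm1}\pi_j^{-1},$$
where each $\pi_j\in A$ is the product of at most $\kappa$ conjugates $g\sigma^{\pm1}g^{-1}$ and of an element of $\Gamma$.
Let $\Delta'$ be the union of the sets $H_Q\times\lambda$, with $\lambda$ twisted. Let $\sigma'$ agree with $\sigma_0$ on $\Delta'$ and be trivial elsewhere.
The twisted lines have odd length, so $\sigma'\in A$. Replacing $\sigma$ by $\sigma'$ does not change the restriction of any $\pi_j$ to $Z$.
So, by \eqref{restr},
$$\rho_v^{b\sigma'}(\gamma)=\theta\,\rho_v^{\sigma'}(\gamma).$$
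Let $\beta'$ be either $b\sigma'$ or $\sigma'$. It lies in $G_{\Delta'}$ and commutes with $H$, so $g\beta'g^{-1}$ depends only on the wall $W=gN\hh$. Call it $\beta'_W$.
For distinct walls the sets $g\Delta'$ are disjoint, and hence the elements $\beta'_W$ commute.
Therefore, the product of the labels from $v$ to $\gamma v$ is $\prod_W(\beta'_W)^{c_W(\gamma)}$. This equals $1$, because $\gamma\in N'$.
Thus $\rho_v^{b\sigma'}(\gamma)=\rho_v^{\sigma'}(\gamma)$, and $\theta=1$.
\end{proof}

\begin{lemma}\label{alt}
Both $J_{v^-}$ and $J_{v^+}$ contain $A$.
\end{lemma}

\begin{proof}
Fix a colour $k$ and write $F_t=\{t\}\times F^{(k)}$. For $v\in\V$ and $x\in X_k$, say that $(v,x)$ is \emph{linked to} $t\in Q$ if $J_v$ contains $\Alt(F_t\cup\{x\})$.
By \eqref{J}, if $(v,x)$ is linked to $t$ and $\gamma v\in\V$, then $(\gamma v,\gamma x)$ is linked to $\gamma t$.

Now take an edge with both ends in $\V$. If it is not dual to a translate of $\hh$, the groups $J_v$ at its ends coincide.
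Suppose that it is dual to $g\hh$, with negative end $w^-$ and positive end $w^+$, and set $\pi=g\sigma g^{-1}$. We claim that
\begin{equation}\label{link}
\textrm{if } \pi x\notin gZ, \textrm{ then } (w^+,x) \textrm{ is linked to } t \textrm{ if and only if } (w^-,\pi x) \textrm{ is.}
\end{equation}
The permutation $\pi$ either fixes $F_t$ pointwise or shifts it by one step. So there are two points $y,y'\in F_t\setminus\{x\}$ with $\pi y,\pi y'\in F_t$.
The $3$-cycle $(\pi x,\pi y,\pi y')$ is supported outside $gZ$, so it commutes with $gbg^{-1}$.
Hence it is the conjugate of $(x,y,y')$ by $P(w^-,w^+)=gbg^{-1}\pi$. The claim follows from \eqref{J}, Lemma \ref{three} and (P1).
In particular, links are transported along all the inner moves fixed in Step 2.

We show next that each pair $(v^\pm,(t,i))$ is linked to its own coordinate $t$. This holds for $i\in F^{(k)}$ by Lemma \ref{three}.
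The property is preserved by inner moves, so by Lemma \ref{inner}(i) it holds throughout a piece as soon as it holds for one pair of that piece.
Suppose that $i-1,i$ are consecutive points of a line of type $W(t)$, with $i$ unmarked. Then $\sigma(t,i-1)=(t,i)\notin Z$.
So, by \eqref{link}, the property passes between these two pieces in both directions. Each cycle has at most one marked point, and hence we reach all pieces.

For $t\in Q$, a junction of kind (a) gives $\sigma(1,i-1)=(t,j)\notin Z$. By \eqref{link}, the pairs $(v^+,(1,i-1))$ and $(v^-,(t,j))$ are linked both to $1$ and to $t$.
By (P1), the groups $J_{v^-}$ and $J_{v^+}$ contain $\Alt(Q\times\tilde I_k)$.

Finally, let $x$ lie in the handle of a leaf. Then $\sigma x$ and $\sigma^{-1}x$ lie in $(Q\times\tilde I_k)\setminus Z$.
By \eqref{link}, each of $(v^+,x)$ and $(v^-,x)$ is linked to some element of $Q$. By Lemma \ref{inner}(ii), the same holds for every point $x$ of the leaf.
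Applying (P1) again, we obtain $\Alt(X_k)$.
\end{proof}

\begin{proposition}\label{onto}
We have $J_v=G$ for every vertex $v$.
\end{proposition}

\begin{proof}
By \eqref{J}, it suffices to consider $J=J_{v^-}=\beta J_{v^+}\beta^{-1}$. By Lemma \ref{alt}, it contains $A$ and $\beta A\beta^{-1}=bAb^{-1}$.
Take $\pi\in A$ which fixes $Z\setminus Y_j$ pointwise and maps $Y_j$ outside $Z$. Then $J$ contains
$$b\pi b^{-1}\pi^{-1}=b_j\,(\pi b_j\pi^{-1})^{-1}.$$
Choose $Y',Y''$, each with $m$ points of each colour, such that $Y,Y',Y''$ are pairwise disjoint.
Conjugating the above element by $A$, we see that $J$ meets $a_jG_{Y'}$ and $a_jG_{Y''}$ for every $j$.
So, for all $a,a'\in B$, it contains elements $ag$ and $a'g'$ with $g\in G_{Y'}$ and $g'\in G_{Y''}$. Their commutator is $[a,a']$.
As $B$ is perfect, $J$ contains $\langle A,B\rangle=G$.
\end{proof}

So far, we know no leaf whose order is not divisible by $|Q|$. To remove the restriction \eqref{cong}, we use the construction itself to produce such leaves.

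\begin{lemma}\label{leaves}
For every prime $p$ dividing $2|Q|$, there is a leaf of order prime to $p$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{onto} with one colour, no leaves and $G=\Alt(X)$. Take $n=|X|=2|Q|n'$, with $n'$ large and prime to $p$.
Let $\Gamma$ act on $X$ through the epimorphism $\rho^\sigma_{v^+}:\Gamma\to\Alt(X)$.
By Lemma \ref{clear}, the set $\Delta$ is clear for this action, and it is a union of at least $2n'$ handles.

Let $p^e$ be the largest power of $p$ dividing $2|Q|$, and let $L$ be the set of all subsets of $X$ of size $p^e$.
Then $|L|=\binom{n}{p^e}\equiv n/p^e\not\equiv0\pmod p$.
The group $\Alt(X)$ is transitive on $L$ and, being perfect, it acts by even permutations.
Let $x\in L$ consist of points taken from $p^e$ distinct handles in $\Delta$. An element of $H$ which stabilizes $x$ fixes each of these points, so the stabilizer is $H\cap N$.
The members of $Hx$ are subsets of $\Delta$, while their images under $D$ are disjoint from $\Delta$. Hence $Hx$ is a handle in $L$.
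\end{proof}

\begin{theorem}\label{general}
Let a finitely generated group $\Gamma$ act without inversions on a CAT(0) cube complex having an admissible hyperplane.
For all $m,r\geq 0$ there is an integer $n_1$ such that $\Gamma$ maps onto every group of type $(m,r)$ with supports in a set whose colours have at least $n_1$ points.
\end{theorem}

\begin{proof}
By Lemma \ref{leaves}, the orders of the leaves generate the finite group $\Z/2|Q|\Z$. So each residue class is represented by a disjoint union of leaves.
Fix one such union for each class. This leaves finitely many choices for the sets $L_k$ in \eqref{cong}, and we apply Proposition \ref{onto} to each of them.
\end{proof}

\section{The cases of hyperbolic groups, Coxeter groups and lattices}\label{cases}

\begin{lemma}\label{hyp}
A non-elementary cubulated hyperbolic group $\Gamma$ has an action with an admissible hyperplane.
\end{lemma}

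\begin{proof}
A CAT(0) cube complex is \emph{essential} if each half-space contains points arbitrarily far from its hyperplane.
By \cite{HT} (see also \cite{FH}), $\Gamma$ acts properly and cocompactly on an essential complex $C$ all of whose hyperplanes are themselves essential.
Subdividing, we may assume that there are no inversions. Choose $\hh$ so that some element maps one of its half-spaces properly into itself; see \cite{CS}.
The group $H$ acts cocompactly on $\hh$. It is quasiconvex and has infinite index.
As there are finitely many orbits of squares, $D$ is a finite union of double cosets $Hd_iH$.

By Agol's theorem \cite{Ag} and \cite{HW}, all quasiconvex subgroups of $\Gamma$ are closed in the profinite topology.
In a hyperbolic group with this property, products of quasiconvex subgroups are closed as well \cite{Mi}. This gives (A1).

The limit set $\Lambda$ of $H$ is closed and nowhere dense in $\partial\Gamma$. Given $g\in\Gamma$ and a subgroup $N$ of finite index, choose $f\in N$ of infinite order
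with both fixed points outside $\Lambda\cup g^{-1}\Lambda$. For large $j$, the hyperplanes $f^j\hh$ and $g^{-1}\hh$ are disjoint, so $gf^j\notin D$. This gives (A2).
An infinite normal subgroup has limit set $\partial\Gamma$. So $\core(H)$ is finite, and (A3) holds.

Finally, let $N$ be normal of finite index. Since $\hh$ is essential, it contains points arbitrarily far from its hyperplane $\hh\cap d_i\hh$, and hence from $d_i\hh$.
As $H\cap N$ acts cocompactly on $\hh$, it cannot stabilize $d_i\hh$. So there is $h_i\in H\cap N$ with $d_i^{-1}h_id_i\notin H$.
Choose $K\geq H$ of finite index containing none of the elements $d_i^{-1}h_id_i$.
Suppose that $d=hd_ih'$, with $h,h'\in H$, centralizes $N$ modulo $\core(K)$. Then $d^{-1}(hh_ih^{-1})d\in K$, whence $d_i^{-1}h_id_i\in K$, a contradiction. This gives (A4).
\end{proof}

For the remaining groups, congruence subgroups suffice to separate hyperplanes, as in \cite{HW2}.

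\begin{lemma}\label{linear}
Suppose that $\Gamma$ also acts on a finite-dimensional real vector space $V$, preserving a symmetric bilinear form. Let $\alpha\in V$ satisfy $(\alpha,\alpha)=1$, and assume that:
\begin{itemize}
\item[(i)] $H$ is the stabilizer of $\alpha$, and $D=\{g\in\Gamma: |(\alpha,g\alpha)|<1\}$;
\item[(ii)] the set $\Xi=\{(\alpha,d\alpha)\mid d\in D\}$ is finite;
\item[(iii)] $\overline V=V/V^\perp$ has dimension at least $2$ and is absolutely irreducible for all subgroups of finite index;
\item[(iv)] some element of $\Gamma$ maps a half-space of $\hh$ properly into itself.
\end{itemize}
Then $\hh$ is admissible.
\end{lemma}

\begin{proof}
Choose bases of $V$ and $\overline V$. The two actions, the form, $\alpha$ and $\Xi$ are defined over a finitely generated subring $R_0$ of $\mathbb R$.
The maximal ideals of $R_0$ have finite index and trivial intersection.
The sets $H$ and $D$ are defined by the equations $g\alpha=\alpha$ and $\prod_{\xi\in\Xi}((\alpha,g\alpha)-\xi)=0$. So (A1) holds.

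Suppose that $gN\subseteq D$, with $N$ of finite index. Passing to a congruence subgroup of $N$, we may assume that $(\alpha,g\gamma\alpha)$ is constant for $\gamma\in N$.
By (iii) and Burnside's theorem, $N$ spans the simple algebra $\mathrm{End}(\overline V)$. The elements $\gamma-1$ span a nonzero ideal, hence the whole algebra.
So $(\alpha,g\varphi\alpha)=0$ for all $\varphi\in\mathrm{End}(\overline V)$, which fails for $\varphi=g^{-1}$. This gives (A2).
Since $\Gamma\alpha$ spans $\overline V$, the group $\core(H)$ acts trivially on $\overline V$. So (A3) follows from (iii) and (iv).

Let $N$ be normal of finite index. Inverting finitely many elements, we may assume that $N$ spans the full matrix ring of $\overline V$ over $R_0$,
and that $\xi^2-1$ is a unit for all $\xi\in\Xi$. Reduce $\overline V$ modulo a maximal ideal, and let $K$ be the stabilizer of the image of $\alpha$.
Then $\core(K)$ acts trivially on the reduction. An element $d$ which centralizes $N$ modulo $\core(K)$ therefore acts as a scalar, and this scalar is $\pm1$ because $d$ preserves the form.
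So $(\alpha,d\alpha)^2-1$ reduces to zero, and $d\notin D$. This gives (A4).
\end{proof}

\begin{lemma}\label{cox}
The groups in cases {\rm(iii)} and {\rm(iv)} of Theorem \ref{main} have actions with an admissible hyperplane.
\end{lemma}

\begin{proof}
We verify the hypotheses of Lemma \ref{linear}.

\noindent\textbf{Case (iii).} Let $V$ be the geometric representation of $\Gamma$. The cube complex of Niblo and Reeves \cite{NR} is finite-dimensional.
Its hyperplanes correspond to the pairs of roots $\pm\alpha$, and those of $\alpha$ and $\alpha'$ cross exactly when $|(\alpha,\alpha')|<1$.
Let $C$ be its subdivision, whose hyperplanes correspond to the roots. Then (i) holds for every root.
The reflections in two crossing hyperplanes generate a finite group, which is conjugate into a finite standard parabolic subgroup. This gives (ii).
Since there are infinitely many reflections, two of them have non-crossing hyperplanes. Let $\alpha$ be a root of one of these. Their product satisfies (iv).

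The group $\Gamma$ is irreducible on $\overline V$ \cite[Chapter V, \S4.7]{Bo}, and absolutely so because it contains a reflection.
The kernel of this action is abelian, while $\Gamma$ has a subgroup of finite index mapping onto $F_2$ \cite{MV}.
So no normal subgroup $N$ of finite index acts on $\overline V$ as an abelian group. Apply Clifford's theorem to $N$ on $\overline V\otimes\mathbb C$.
If there are several homogeneous components, some reflection moves one of them. Then they have dimension $1$, and $N$ acts as an abelian group.
So there is one component, and $\Gamma$ preserves a tensor decomposition $U\otimes U'$, where $N$ is irreducible on $U$ and trivial on $U'$. Here $\dim U\geq2$.
A reflection is not a tensor product of two matrices of size at least $2$. Hence $\dim U'=1$, and (iii) holds.

\noindent\textbf{Case (iv).} Let $V=\mathbb R^{d,1}$, and let $\alpha$ be a unit normal to the given hyperplane.
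By the covolume assumption, $H$ is finitely generated and the translates of the hyperplane form a locally finite family.
Let $C$ be the subdivision of the cube complex dual to this family \cite{CN}. Then (i) holds, and (iii) follows from the Borel density theorem.
For (iv), take a large power of a loxodromic element whose fixed points lie on opposite sides of the hyperplane.

For (ii) we use a standard argument. Fix $o\in\HH^d$ lying on none of the hyperplanes, and let $\Gamma^+$ be the set of $g\in\Gamma$ such that $go$ is on the positive side of the given one.
In a Cayley graph of $\Gamma$, the edges leaving $\Gamma^+$ form finitely many $H$-orbits.
So they lie in a connected $H$-invariant subgraph $\Sigma$ having finitely many $H$-orbits of vertices.
If $g\Sigma\cap\Sigma=\emptyset$, then $g\Sigma$ lies on one side of $\Gamma^+$, and $\Sigma$ on one side of $g\Gamma^+$.
The intersection of the two opposite sides has no edge leaving it, so it is empty.
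On the other hand, when two of the hyperplanes cross, all four quadrants meet $\Gamma o$, because the limit set of $\Gamma$ is the whole sphere.
Hence $d\Sigma\cap\Sigma\neq\emptyset$ for all $d\in D$. So $D$ is a finite union of double cosets of $H$, and (ii) follows.
\end{proof}

\section{Conclusions}\label{concl}

It remains to identify the target groups as groups with supports.

\begin{proof}[Proof of Theorem \ref{main}]
The fundamental group of a closed hyperbolic $3$-manifold is cubulated, by \cite{KM} and \cite{BW}.
By Thurston's Dehn filling theorem \cite{Th}, that of an orientable cusped manifold maps onto that of a closed one. So case (ii) reduces to case (i).
By Lemmas \ref{hyp} and \ref{cox}, we may apply Theorem \ref{general} in the other three cases. Type $(0,0)$ gives the alternating groups.

For even $q$ we have $\Omega_{2n+1}(q)\cong\Sp_{2n}(q)$. Let $G$ be any of the other classical groups in the statement.
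Write its natural module as a direct sum $V=\bigoplus_{x\in X}V_x$, orthogonal when there is a form, as follows:
\begin{itemize}
\item for $\SL_n(q)$, $\SU_n(q^2)$ and $\Omega_{2n+1}(q)$, the $V_x$ are spanned by the vectors of a basis, orthonormal in the last two cases;
\item for $\Sp_{2n}(q)$ and $\Omega_{2n}^+(q)$, the $V_x$ are hyperbolic planes;
\item for $\Omega_{2n}^-(q)$, there are two colours: $V_x$ is a hyperbolic plane for $x\in X_1$ and an anisotropic plane for $x\in X_2$,
where $|X_2|$ is odd and differs from $n/2$ by at most $1$.
\end{itemize}
The group $A$ permutes the summands of each colour, and lies in $G$ because it is perfect.
Set $V_Y=\bigoplus_{x\in Y}V_x$. Let $G_Y$ consist of the elements of $G$ which preserve $V_Y$ and fix $V_{X\setminus Y}$ pointwise. Then $G$ has supports in $X$.

Take $Y$ with $8$ points of each colour, and let $B\leq G_Y$ be the corresponding quasisimple classical group of $V_Y$. It is generated by two elements \cite{St}.
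We claim that $G=\langle A,B\rangle$. For $\SL_n(q)$, the conjugates of $B$ contain all elementary matrices.
In the other cases, choose $Y_0\subset Y$ with $7$ points of each colour, and a hyperbolic pair $e,f$ in $V_{Y_0}$.
The group $G$ is generated by the unipotent radicals of the stabilizers of $\langle e\rangle$ and $\langle f\rangle$.
Modulo a group of transvections contained in $B$, each radical is naturally isomorphic to the additive group $\langle e,f\rangle^\perp$.
This space is the sum of its intersections with the spaces $V_{\pi Y}$, where $\pi\in A$ and $\pi Y\supset Y_0$.
So both radicals lie in the group generated by the conjugates $\pi B\pi^{-1}$, which proves the claim.

Thus $G$ has type $(8,2)$ for every $q$, and the bound given by Theorem \ref{general} depends only on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rings}]
Use one colour. Let $X$ index, respectively, the standard basis of $R^n$, the $n$ standard hyperbolic planes of $\Z^{2n}$, or a basis of $F_n$.
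Let $G_Y$ consist of the elements which preserve the summand, or free factor, indexed by $Y$ and fix the complementary one pointwise.
For $|Y|=3$, take $B=\El_3(R)$, $\Sp_6(\Z)$ or $\SAut(F_3)$. In each case $B$ is perfect and finitely generated.
Its conjugates under $\Alt(X)$ contain all elementary matrices, all elementary symplectic matrices, or all Nielsen transvections, and these generate the target group.
So the target has type $(3,r)$, with $r$ independent of $n$, and Theorem \ref{general} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} I. Agol, The virtual Haken conjecture, with an appendix by I. Agol, D. Groves and J. Manning, \emph{Doc. Math.} \textbf{18} (2013), 1045--1087.

\bibitem{BW} N. Bergeron and D.T. Wise, A boundary criterion for cubulation, \emph{Amer. J. Math.} \textbf{134} (2012), 843--859.

\bibitem{Bo} N. Bourbaki, \emph{Lie groups and Lie algebras, Chapters 4--6}, Springer, 2002.

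\bibitem{Bu} M. Buran, Alternating quotients of right-angled Coxeter groups, \emph{Groups Geom. Dyn.} \textbf{15} (2021).

\bibitem{CCKW} P.-E. Caprace, M. Conder, M. Kaluba and S. Witzel, Hyperbolic generalized triangle groups, property (T) and finite simple quotients, \emph{J. Lond. Math. Soc.} \textbf{106} (2022).

\bibitem{CS} P.-E. Caprace and M. Sageev, Rank rigidity for CAT(0) cube complexes, \emph{Geom. Funct. Anal.} \textbf{21} (2011), 851--891.

\bibitem{CN} I. Chatterji and G. Niblo, From wall spaces to CAT(0) cube complexes, \emph{Internat. J. Algebra Comput.} \textbf{15} (2005), 875--885.

\bibitem{Co} M.D.E. Conder, Generators for alternating and symmetric groups, \emph{J. London Math. Soc.} \textbf{22} (1980), 75--86.

\bibitem{CMT} M. Conder, G. Martin and A. Torstensson, Maximal symmetry groups of hyperbolic three-manifolds, \emph{New Zealand J. Math.} \textbf{35} (2006), 37--62.

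\bibitem{DM} J.D. Dixon and B. Mortimer, \emph{Permutation groups}, Springer, 1996.

\bibitem{Ev} B. Everitt, Alternating quotients of Fuchsian groups, \emph{J. Algebra} \textbf{223} (2000), 457--476.

\bibitem{FH} E. Fioravanti and M. Hagen, Deforming cubulations of hyperbolic groups, \emph{J. Topol.} \textbf{14} (2021), 877--912.

\bibitem{GR} C. Godsil and G. Royle, \emph{Algebraic graph theory}, Springer, 2001.

\bibitem{HT} M.F. Hagen and N.W.M. Touikan, Panel collapse and its applications, \emph{Groups Geom. Dyn.} \textbf{13} (2019), 1285--1334.

\bibitem{HW} F. Haglund and D.T. Wise, Special cube complexes, \emph{Geom. Funct. Anal.} \textbf{17} (2008), 1551--1620.

\bibitem{HW2} F. Haglund and D.T. Wise, Coxeter groups are virtually special, \emph{Adv. Math.} \textbf{224} (2010), 1890--1903.

\bibitem{JM} D. Johnson and J.J. Millson, Deformation spaces associated to compact hyperbolic manifolds, in: \emph{Discrete groups in geometry and analysis}, Birkh\"auser, 1987, 48--106.

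\bibitem{KM} J. Kahn and V. Markovic, Immersing almost geodesic surfaces in a closed hyperbolic three manifold, \emph{Ann. of Math.} \textbf{175} (2012), 1127--1190.

\bibitem{KW} I. Kapovich and D.T. Wise, The equivalence of some residual properties of word-hyperbolic groups, \emph{J. Algebra} \textbf{223} (2000), 562--583.

\bibitem{LS96} M.W. Liebeck and A. Shalev, Classical groups, probabilistic methods, and the $(2,3)$-generation problem, \emph{Ann. of Math.} \textbf{144} (1996), 77--125.

\bibitem{LS04} M.W. Liebeck and A. Shalev, Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks, \emph{J. Algebra} \textbf{276} (2004), 552--601.

\bibitem{LS05} M.W. Liebeck and A. Shalev, Fuchsian groups, finite simple groups and representation varieties, \emph{Invent. Math.} \textbf{159} (2005), 317--367.

\bibitem{LST} M.W. Liebeck, A. Shalev and P.H. Tiep, Character ratios, representation varieties and random generation of finite groups of Lie type, \emph{Adv. Math.} \textbf{374} (2020).

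\bibitem{LR} D.D. Long and A.W. Reid, Simple quotients of hyperbolic $3$-manifold groups, \emph{Proc. Amer. Math. Soc.} \textbf{126} (1998), 877--880.

\bibitem{LT} A. Lucchini and M.C. Tamburini, Classical groups of large rank as Hurwitz groups, \emph{J. Algebra} \textbf{219} (1999), 531--546.

\bibitem{LTW} A. Lucchini, M.C. Tamburini and J.S. Wilson, Hurwitz groups of large rank, \emph{J. London Math. Soc.} \textbf{61} (2000), 81--92.

\bibitem{MV} G.A. Margulis and \`E.B. Vinberg, Some linear groups virtually having a free quotient, \emph{J. Lie Theory} \textbf{10} (2000), 171--180.

\bibitem{Mi} A. Minasyan, Separable subsets of GFERF negatively curved groups, \emph{J. Algebra} \textbf{304} (2006), 1090--1100.

\bibitem{NR} G.A. Niblo and L.D. Reeves, Coxeter groups act on CAT(0) cube complexes, \emph{J. Group Theory} \textbf{6} (2003), 399--413.

\bibitem{OW} Y. Ollivier and D.T. Wise, Cubulating random groups at density less than $1/6$, \emph{Trans. Amer. Math. Soc.} \textbf{363} (2011), 4701--4733.

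\bibitem{PT} M.A. Pellegrini and M.C. Tamburini Bellani, The $(2,3)$-generation of the finite simple odd-dimensional orthogonal groups, arXiv:2306.02390.

\bibitem{St} R. Steinberg, Generators for simple groups, \emph{Canad. J. Math.} \textbf{14} (1962), 277--283.

\bibitem{TWG} M.C. Tamburini, J.S. Wilson and N. Gavioli, On the $(2,3)$-generation of some classical groups, I, \emph{J. Algebra} \textbf{168} (1994), 353--370.

\bibitem{Th} W.P. Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton University, 1980.

\bibitem{Wi} H. Wilton, Alternating quotients of free groups, \emph{Enseign. Math.} \textbf{58} (2012), 49--60.

\bibitem{Ws} D.T. Wise, Cubulating small cancellation groups, \emph{Geom. Funct. Anal.} \textbf{14} (2004), 150--214.

\end{thebibliography}

\end{document}
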